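\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Fk}{{\mathcal F}}
\newcommand{\Bk}{{\mathcal B}}
\newcommand{\bx}{{\bf x}}
\newcommand{\bp}{{\bf p}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Slices of invariant sets and averages in two bases]
{Slices of $(\times m,\times n)$-invariant sets and nonconventional
ergodic averages in two bases}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For multiplicatively independent $m$ and $n$, we find the optimal upper bound for the
Hausdorff dimension of an oblique slice of a closed $(\times m,\times n)$-invariant subset of
the torus, in terms of the dimension $s$ of the set. The expected bound $\max\{0,s-1\}$ holds
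when $s\le 1/2$ or $s\ge 3/2$, and fails in between, already for Bedford--McMullen carpets.
The same method gives the dimension spectrum of the averages
$\frac1N\sum_{k<N}\varphi(n^kx,m^kx)$, for every continuous $\varphi$, on an explicit range.
\end{abstract}

\maketitle

\section{Introduction.}

Fix integers $2\le m<n$ and put $\alpha=\log m/\log n$. A function $\varphi$ on the torus $\T^2$
gives rise to nonconventional ergodic averages, with level sets
$$
A_\theta:=\Bigl\{x\in[0,1]:\ \lim_{N\to\infty}\frac1N\sum_{k=0}^{N-1}\varphi(n^kx,m^kx)=\theta\Bigr\}
$$
and dimension spectrum $\theta\mapsto\dim_H(A_\theta)$. Such spectra were first studied, for powers
of a single map, by Fan, Liao and Ma \cite{FLM} and by Kifer \cite{kifer}. Peres and Solomyak
\cite{PS} computed the spectrum for the averages of $\omega_k\omega_{2k}$, where $\omega_k$ are the
binary digits of $x$; here $m=2$ and $n=4$. Independently, Fan, Schmeling and Wu \cite{FSW} treated a
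larger class of averages along geometric progressions. Both works build on the analysis of the
multiplicative golden mean shift $X_G=\{x:\ \omega_k\omega_{2k}=0\ \mbox{for all}\ k\}$ by Kenyon,
Peres and Solomyak \cite{KPS}. An analogy with self-affine carpets is noted in \cite{KPS,PS}.

Our starting point is that these sets are \emph{slices} of self-affine sets. Let
$T(x,y)=(nx,my)$ on $\T^2$. Then $A_\theta$ is the intersection of the diagonal with the set
$E_\theta\subset\T^2$ on which the ordinary Birkhoff averages of $\varphi$ under $T$ tend to
$\theta$. Similarly, for a nonempty $D\subset\{0,\dots,n-1\}\times\{0,\dots,m-1\}$ consider the
Bedford--McMullen carpet
$$
K(D):=\Bigl\{\Bigl(\sum_{k\ge1}x_kn^{-k},\ \sum_{k\ge1}y_km^{-k}\Bigr):\ (x_k,y_k)\in D\
\mbox{for all}\ k\Bigr\}.
$$
If $D$ has $\rho$ nonempty rows, of sizes $t_j$, then the Hausdorff, box and Assouad dimensions of
$K=K(D)$ are \cite{Bedf,McM,Mackay}
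\begin{equation}\label{eq-dims}
\begin{gathered}
\dim_H(K)=\log_m\sum_jt_j^\alpha,\qquad \dim_B(K)=(1-\alpha)\log_m\rho+\log_n|D|,\\
\dim_A(K)=\log_m\rho+\max_j\log_nt_j .
\end{gathered}
\end{equation}
The set $X_G$ is the diagonal slice of a carpet with $m=2$, $n=4$ and rows of sizes $4$ and $2$.
This carpet has dimension $1.771\ldots$, while $\dim_H(X_G)=0.811\ldots$. So the diagonal is an
exception to Marstrand's inequality
\begin{equation}\label{eq-marst}
\dim_H(K\cap\ell)\le\max\{0,\ \dim_H(K)-1\},
\end{equation}
which holds for almost every line $\ell$ in each direction \cite{Marstrand}.

One expects no such exceptions when $m$ and $n$ are \emph{independent}, that is, when $\alpha$ is
irrational. Call a line \emph{oblique} if it is parallel to neither axis. Furstenberg \cite{furst}
conjectured that for independent bases (\ref{eq-marst}) holds for all oblique lines and all closed
$T$-invariant \emph{product} sets $K$. This was proved by Shmerkin \cite{Sh} and Wu \cite{Wu}, and
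again by Austin \cite{Austin}. Whether it holds for all carpets was asked by Algom \cite{Algom},
Fraser \cite[Question 8.3]{Fraser}, and Algom and Wu \cite{AW}; see also the survey \cite{ShICM}.
For carpets, Algom obtained the bound $\max\{0,\dim_A(K)-1\}$, and Algom and Wu improved it to
\begin{equation}\label{eq-AW}
\dim_H(K\cap\ell)\le\max\Bigl\{0,\ \frac{\dim_H(K)}{\dim_A(K)}\,\bigl(\dim_A(K)-1\bigr)\Bigr\}.
\end{equation}

We show that the answer is negative, and we find the bound which replaces (\ref{eq-marst}) for
arbitrary closed invariant sets. Subsets of $\T^2$ are regarded as periodic subsets of the plane. Let
$$
\Psi(s):=\begin{cases}0,& s\le 1/2,\\ s-1/2,& 1/2\le s\le 1,\\ 1/2,& 1\le s\le 3/2,\\
s-1,& s\ge 3/2.\end{cases}
$$

\begin{theorem}\label{th-main}
Let $m,n$ be independent, and let $K\subset\T^2$ be a closed set with $TK\subset K$. Then
$$
\dim_H(K\cap\ell)\le\Psi(\dim_H(K))\quad\mbox{for every oblique line}\ \ell.
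$$
The function $\Psi$ is optimal: for every $s\in[0,2]$ and $\eps>0$ there are a carpet $K$ with
independent bases and an oblique line $\ell$ such that $|\dim_H(K)-s|<\eps$ and
$\dim_H(K\cap\ell)>\Psi(s)-\eps$.
\end{theorem}

Theorem~\ref{th-main} follows from a more precise result on carpets.

\begin{theorem}\label{th-carpet}
{\bf (i)} For every carpet $K$ with independent bases and every oblique line $\ell$,
\begin{align}
\dim_H(K\cap\ell)&\le\max\Bigl\{0,\ \dim_H(K)-1,\ \frac{\dim_A(K)-1}{2}\Bigr\},\label{eq-H}\\
\overline{\dim}_B(K\cap\ell)&\le\max\Bigl\{0,\ \dim_B(K)-1,\ \frac{\dim_A(K)-1}{1+\alpha}\Bigr\}.
\label{eq-B}
\end{align}

{\bf (ii)} Let $1<s^*\le2$ and $s^*/2\le s\le s^*$. There are carpets $K_r$, each with independent
bases, such that $\dim_H(K_r)\to s$, $\dim_B(K_r)\to s$, $\dim_A(K_r)\to s^*$, and
$$
\sup_{\ell\ {\rm oblique}}\dim_H(K_r\cap\ell)\to\max\Bigl\{s-1,\ \frac{s^*-1}{2}\Bigr\}.
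$$

{\bf (iii)} For any $m<n$, let $K_G$ be the carpet defined by $x_ky_k=0$ for all $k$, so that
$\dim_H(K_G)=\log_m(2m-1)$. Some oblique line through the origin satisfies
$$
\dim_H(K_G\cap\ell)\ge\frac{\alpha(1-\alpha)}{1+\alpha(1-\alpha)}\,.
$$
\end{theorem}

We now return to the averages. Identify a point of $\T^2$ with its digit sequence, and let $\varphi$
be a continuous real function on $(\{0,\dots,n-1\}\times\{0,\dots,m-1\})^\N$. This covers continuous
functions on $\T^2$ and functions of finitely many digits. For words $u,v$ of length $r$ in bases
$n,m$ respectively, let $\varphi_r(u,v)$ be the minimum of $\frac1r\sum_{k<r}\varphi\circ T^k$ over the
sequences starting with $(u,v)$. Put
\begin{equation}\label{eq-P}
\begin{gathered}
P_r(\tau):=\frac1r\log_m\sum_v\Bigl(\sum_un^{r\tau\varphi_r(u,v)}\Bigr)^\alpha,\qquad
P(\tau):=\lim_{r\to\infty}P_r(\tau),\\
f(\theta):=\inf_{\tau\in\R}\bigl(P(\tau)-\tau\theta\bigr).
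\end{gathered}
\end{equation}
The limit exists by (\ref{eq-Pr}) below, and $P=P_1$ if $\varphi$ depends only on $(x_1,y_1)$.
The function $f$ is the dimension spectrum of the planar sets $E_\theta$, see \cite{BaMe,BaFe},
but we shall not use this fact.

\begin{theorem}\label{th-spec}
Let $m,n$ be independent and $\min\varphi\le\theta\le\max\varphi$. Then
$$
\dim_H(A_\theta)\ge f(\theta)-1 .
$$
Equality holds if the infimum in (\ref{eq-P}) is unchanged when restricted to those $\tau$ for which
\begin{equation}\label{eq-range}
P(\tau)\ge\max(\tau\varphi)+3/2 .
\end{equation}
Both assertions also hold for $E_\theta\cap\ell$ in place of $A_\theta$, for every oblique line $\ell$.
\end{theorem}

\noindent{\bf Remarks.}

1. By (\ref{eq-dims}), every carpet has $\frac12\dim_A(K)\le\dim_H(K)\le\dim_A(K)$. Hence
(\ref{eq-H}) implies (\ref{eq-AW}), and by Theorem~\ref{th-carpet}(ii) it is the best continuous bound
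in terms of these two dimensions. Algom and Wu \cite{AW} also proved (\ref{eq-AW}) with packing
dimension in place of $\dim_H$; that bound follows from (\ref{eq-B}).

2. For $m=2^6$ and $n=3^6$, the carpet $K_G$ has dimension less than $1.165$ and a slice of dimension
greater than $0.188$. In fact (\ref{eq-marst}) fails for some closed $T$-invariant set for
\emph{every} pair $m<n$: take $\bigcup_{i<r}T^iK_G$, where $K_G$ has bases $m^r,n^r$ and $r$ is large.
Theorem~\ref{th-carpet}(ii) shows that the failure persists if $\dim_H(K)$ is replaced by $\dim_B(K)$.

3. Since $P(\tau)\ge2+\min(\tau\varphi)$, condition (\ref{eq-range}) holds whenever
$|\tau|(\max\varphi-\min\varphi)\le1/2$.

4. Here is the analog of the result of \cite{PS} for the bases $2$ and $3$. Let $A_\theta$ be the set of
numbers whose $k$-th binary digit and $k$-th ternary digit are both nonzero for a set of $k$ of density
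$\theta$. Then, with $\alpha=\log_32$,
$$
\dim_H(A_\theta)=\inf_{\tau\in\R}\Bigl[\log_2\bigl(2+(1+2\cdot3^\tau)^\alpha\bigr)-\tau\theta\Bigr]-1
\quad\mbox{for}\ 0\le\theta\le\tfrac12 .
$$
In particular, $\dim_H(A_0)=\log_2(3/2)$. Indeed, $P(\tau)-\tau$ is decreasing, and at $3^\tau=5/2$
we have $P(\tau)-\tau=1.515\ldots$ and $P'(\tau)=0.506\ldots$.

5. For slices of carpets with large Assouad dimension see \cite{AW2}. In another direction,
Shmerkin and Usuki \cite{SU} recently proved slicing theorems for non-homogeneous self-similar sets.

\section{Preliminaries and the scheme of the proof.}

From now on, logarithms and entropies are to the base $m$ unless another base is shown. The number
$\alpha$ is assumed irrational, except in Theorem~\ref{th-carpet}(iii). We write $x_i$ for the base $n$
digits of $x$ and $y_i$ for the base $m$ digits of $y$. \emph{Passing to the $r$-th power} means
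replacing $m,n$ by $m^r,n^r$, so that words of length $r$ become digits. This does not change $\alpha$,
and a carpet remains a carpet. Lower bounds will come from Billingsley's lemma.

\begin{lemma}[see Prop.~4.9 in \cite{falconer} and Section 2 of \cite{Austin}]\label{lem-bill}
Let $\nu$ be a Borel probability measure on $[0,1]$, and let $I_k(x)$ be the $q$-adic interval of
length $q^{-k}$ containing $x$. If $\liminf_k-\frac1k\log_q\nu(I_k(x))\ge\gamma$ for $\nu$-a.e.\ $x$,
then every set of positive measure has Hausdorff dimension at least $\gamma$.
\end{lemma}

Let $b(k):=\lfloor\alpha k\rfloor$. A \emph{square of level $k$} is a closed rectangle in $[0,1]^2$
specified by the digits $x_1,\dots,x_{b(k)}$ and $y_1,\dots,y_k$. Its sides lie between $m^{-k}$ and
$nm^{-k}$. Its \emph{descendants} are the squares obtained by specifying more digits. Going from level
$k$ to level $k+L$ adds a \emph{block}
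$$
(x_{b(k)+1}\dots x_{b(k+L)};\ y_{k+1}\dots y_{k+L}),
$$
whose first word has length $\lfloor\alpha L\rfloor$ or $\lceil\alpha L\rceil$. Let $\Bk_L$ be the finite
set of such blocks. If $Q$ has level $k$, then a descendant $Q'$ of level $k+NL$ is given by $N$
successive blocks $\xi_1(Q'),\dots,\xi_N(Q')\in\Bk_L$.

Independence of the bases enters the proofs only through the next lemma.

\begin{lemma}\label{lem-key}
For every $\lambda\ne0$ and $L\ge1$ there is $N_0$ with the following property. Let $N\ge N_0$, let
$\ell$ be a line of slope $\lambda$, let $Q$ be a square of any level $k$, and let
$w_1,\dots,w_N:\Bk_L\to[0,1]$ satisfy $\sum_\xi w_j(\xi)\le m^L$. Then
\begin{equation}\label{eq-key}
\sum_{Q'}\ \prod_{j=1}^Nw_j(\xi_j(Q'))\le m^N,
\end{equation}
where $Q'$ runs over the descendants of $Q$ of level $k+NL$ which meet $\ell$. In particular, for any
sets $G_j\subset\Bk_L$, the number of such $Q'$ with $\xi_j(Q')\in G_j$ for all $j$ is at most
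\begin{equation}\label{eq-count}
m^N\prod_{j=1}^N\max\{1,\ |G_j|m^{-L}\}.
\end{equation}
\end{lemma}

This is a non-stationary, weighted version of the Shmerkin--Wu theorem; the factor $m^N$ is negligible
for large $L$. Its proof uses Furstenberg's method of magnification \cite{furst} and an entropy form of
Austin's argument \cite{Austin}.

In (\ref{eq-count}) nothing is gained at the scales where $|G_j|<m^L$. The same obstacle appears in
\cite{AW}, and our examples show that it is real. To bound its effect, we split the exponent $1$
between the two coordinates and pay separately for the excess in each. The horizontal digit in
position $i$ is seen at the same scale as the vertical digit in position $i/\alpha$, and this delay is
removed by telescoping, as in \cite{McM,PS}. The result is the following lemma, which gives all our
upper bounds.

\begin{lemma}\label{lem-upper}
Let $D$ be a digit set, $c\in[0,1]$, and $\ell$ an oblique line. Let $g_1\ge0$ be a function on the
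nonempty rows of $D$ and $g_2\ge0$ a function on $D$, such that
\begin{equation}\label{eq-kraft}
\sum_jm^{-g_1(j)}\le m^c,\qquad\sum_{i:\,(i,j)\in D}n^{-g_2(i,j)}\le n^{1-c}\quad\mbox{for every}\ j .
\end{equation}

{\bf (i)} For $\beta\ge0$, the points of $\ell$ which have an expansion in $D^\N$ with
$$
\limsup_{k\to\infty}\frac1k\sum_{i=1}^k\bigl(g_1(y_i)+g_2(x_i,y_i)\bigr)\le\beta
$$
form a set of Hausdorff dimension at most $\beta$.

{\bf (ii)} $\overline{\dim}_B(K(D)\cap\ell)\le\max_D(\alpha g_1+g_2)+(1-\alpha)\max g_1$.
\end{lemma}

The lower bound in Theorem~\ref{th-spec} concerns one given line, so we cannot average over translates.
It rests on the next lemma, which is also deduced from the upper bound (\ref{eq-count}). Here $n$-adic
intervals are half-open.

\begin{lemma}\label{lem-lower}
Let $\lambda\ne0$, $\eps>0$, $B\subset\{1,\dots,m-2\}$, $t\in\{1,\dots,n\}$, and
$$
0<\gamma<\gamma_0:=\log_m|B|+\log_nt-1 .
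$$
There are arbitrarily large $M$ with the following property. Let $z\in\R$, $k\ge0$, let $I\subset[0,1)$
be an $n$-adic interval of length $n^{-b(k)}$, and let $V_i\subset\{0,\dots,n-1\}$ be sets with
$|V_i|\ge t$. Then $I$ contains at least $m^{\gamma M}$ $n$-adic intervals of length $n^{-b(k+M)}$ on
which $x$ and $y=\lambda x+z\pmod1$ satisfy
\begin{align*}
x_i\in V_i&\quad\mbox{for all}\ i\in(b(k),b(k+M)],\\
y_i\in B\ &\quad\mbox{for all but at most $\eps M$ indices}\ i\in(k,k+M].
\end{align*}
\end{lemma}

The examples in Theorem~\ref{th-carpet} are elementary. At a geometric sequence of scales, the two grids
are nearly commensurable along the line. Many pieces of the slice are then in the same position
relative to both grids, so they all survive a long range of scales in which every digit is prescribed.

\section{Proofs}

\begin{proof}[Proof of Lemma~\ref{lem-key}]
To get (\ref{eq-count}), apply (\ref{eq-key}) to $w_j={\bf 1}_{G_j}/\max\{1,|G_j|m^{-L}\}$.
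Suppose that (\ref{eq-key}) fails for arbitrarily large $N$, each time with its own $\ell$, $Q$ and $w_j$.
Round the values of the $w_j$ up to positive multiples of $1/q$, for a large fixed integer $q$. Then all
the $w_j$ lie in one finite set of functions $w:\Bk_L\to(0,1]$ with $\sum_\xi w(\xi)\le m^{L+1/2}$.

\smallskip
{\em Step 1: a stationary process.} Choose $Q'$ at random, with probability proportional to its term
in (\ref{eq-key}). Its blocks satisfy
\begin{equation}\label{eq-gibbs}
\sum_{j=1}^N\bigl(H(\xi_j\mid\xi_1,\dots,\xi_{j-1})+\E\log w_j(\xi_j)\bigr)>N,
\end{equation}
because the left side is the logarithm of the sum in (\ref{eq-key}). Rescale the ancestor of $Q'$ of
level $k_j=k+(j-1)L$ to the unit square. Then $\ell$ becomes a line $y=\lambda n^{u_j}x+z_j$, where
$u_j=\alpha k_j-b(k_j)\in[0,1]$ and $|z_j|\le1+n|\lambda|$. Let $|\xi|$ be the length of the first word
of a block $\xi$, and let $(\bar x(\xi),\bar y(\xi))$ be the point whose digits are $\xi$ followed by
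zeros. Then
\begin{equation}\label{eq-rec}
u_{j+1}=u_j+\alpha L-|\xi_j|,\qquad
z_{j+1}=m^L\bigl(z_j+\lambda n^{u_j}\bar x(\xi_j)-\bar y(\xi_j)\bigr).
\end{equation}
The variables $(u_j,z_j,w_j,\xi_j)$ take values in a fixed compact space. Extend this sequence by a
constant to all $j\in\Z$, shift it so that a uniformly chosen index in $\{1,\dots,N\}$ becomes index $1$,
and take a subsequential weak limit as $N\to\infty$. We get a stationary process, denoted by the same
letters. It satisfies the closed conditions (\ref{eq-rec}) almost surely.

Let $\Fk_j$ be generated by all the $u_i$ and $w_i$, the $z_i$ with $i\le j$, and the $\xi_i$ with $i<j$.
By (\ref{eq-rec}), $\Fk_{j+1}=\Fk_j\vee\sigma(\xi_j)$. We claim that
\begin{equation}\label{eq-h}
h+\E\log w_1(\xi_1)\ge1,\qquad\mbox{where}\ h:=H(\xi_1\mid\Fk_1).
\end{equation}
Indeed, let $\mathcal P$ be a finite partition which depends on finitely many generators of $\Fk_1$ and
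whose cells have null boundaries. Before the limit, $\mathcal P$ is determined by the random index and
the preceding blocks. So (\ref{eq-gibbs}) gives $H(\xi_1\mid\mathcal P)+\E\log w_1(\xi_1)\ge1$, and this
passes to the limit. Letting $\mathcal P$ increase to $\Fk_1$ proves (\ref{eq-h}).

Since $\Fk_1$ contains the whole past of the process, it contains the invariant events up to null sets.
Thus the left side of (\ref{eq-h}) is the average of its values over the ergodic components, and we may
assume that the process is ergodic. We have $h>0$, because $w_1\le1$. Also, $u_1$ is uniform on $[0,1]$,
because $u_{j+1}\equiv u_j+\alpha L\pmod 1$ and $\alpha$ is irrational.

\smallskip
{\em Step 2: two points determine the slope.} Let $(\xi_j')_{j\ge1}$ be a copy of $(\xi_j)_{j\ge1}$ which
is conditionally independent of it, given $\Fk_1$. Let $p,p'\in[0,1]^2$ be the points with digits
$\xi_1\xi_2\dots$ and $\xi_1'\xi_2'\dots$. Iterating (\ref{eq-rec}) shows that both lie on the line
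$y=\lambda n^{u_1}x+z_1$. By the ergodic theorem,
$$
-\frac1R\log\Prob(\xi_1,\dots,\xi_R\mid\Fk_1)=-\frac1R\sum_{j=1}^R\log\Prob(\xi_j\mid\Fk_j)\to h>0
\quad\mbox{a.s.}
$$
So the conditional law of $(\xi_j)_{j\ge1}$ has no atoms. A point has at most four expansions, and the
lengths $|\xi_j|$ are $\Fk_1$-measurable. Hence $p\ne p'$ almost surely.

For large $R$ put
$$
\Xi=(\xi_j)_{j=1}^R,\quad\Xi'=(\xi_j')_{j=1}^R,\quad W=(w_j)_{j=1}^R,\quad U=\lfloor m^{LR}u_1\rfloor .
$$
The pair $(\Xi,\Xi')$ determines $p$ and $p'$ up to $O(m^{-LR})$. On the event $|p-p'|>\delta$ it
therefore determines the slope $\lambda n^{u_1}$ up to $O_\delta(m^{-LR})$, which leaves $O_\delta(1)$
values for $U$. So $H(U\mid\Xi,\Xi')\le O_\delta(1)+LR\cdot\Prob(|p-p'|\le\delta)$ for each $\delta>0$,
and thus
\begin{equation}\label{eq-e1}
H(U\mid\Xi,\Xi')=o(R).
\end{equation}
The factor generated by $(u_j)$ is a rotation and has zero entropy. By the Abramov--Rokhlin formula,
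conditioning on it does not change the entropy rate of the finite-valued process $(\xi_j,w_j)$. Hence
\begin{equation}\label{eq-e2}
H(U\mid\Xi,W)=H(U)-H(\Xi,W)+H(\Xi,W\mid U)\ge LR-o(R).
\end{equation}
By conditional independence, $H(\Xi'\mid\Xi,W,U)\ge H(\Xi'\mid\Fk_1)=hR$. Together with (\ref{eq-e1})
and (\ref{eq-e2}), this gives
$$
H(\Xi'\mid W)\ge H(\Xi',U\mid\Xi,W)-H(U\mid\Xi,\Xi')\ge(L+h)R-o(R).
$$
On the other hand, $H(\xi_1\mid w_1)+\E\log w_1(\xi_1)\le L+\frac12$ by Jensen's inequality. In view of
(\ref{eq-h}),
$$
H(\Xi'\mid W)\le R\,H(\xi_1\mid w_1)\le(L+h-\tfrac12)R,
$$
which is a contradiction for large $R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-upper}]
Set $g_1$ and $g_2$ equal to $+\infty$ where they are undefined. For a square $Q$ of level $k$ let
$$
\|Q\|:=\prod_{i\le k}m^{-g_1(y_i)}\prod_{i\le b(k)}n^{-g_2(x_i,y_i)},
$$
and let $Z_k$ be the sum of $\|Q\|$ over the squares of level $k$ which meet $\ell$. We claim that
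\begin{equation}\label{eq-Z}
Z_k\le m^{o(k)}.
\end{equation}
Fix $L$, take $N=N_0$ from Lemma~\ref{lem-key}, and let $k$ be so large that $b(k+NL)\le k$. A square $Q$
of level $k$ then specifies $y_i$ for all $i\le b(k+NL)$. So its descendants of level $k+NL$ satisfy
$\|Q'\|=\|Q\|\prod_{j}v_j(\xi_j(Q'))$, with functions $v_j:\Bk_L\to[0,1]$ which depend only on $Q$. By
(\ref{eq-kraft}),
$$
\sum_\xi v_j(\xi)\le m^{cL}n^{(1-c)(\alpha L+1)}\le nm^L .
$$
Lemma~\ref{lem-key} with $w_j=v_j/n$ gives $Z_{k+NL}\le(mn)^NZ_k$. Therefore
$\limsup_k\frac1k\log Z_k\le\frac1L\log(mn)$, and (\ref{eq-Z}) follows.

(ii) Let $\beta$ be the asserted bound. The carpet is covered by the squares of level $k$ with $\|Q\|>0$,
and for these
$$
-\log\|Q\|=\frac1\alpha\sum_{i\le b(k)}\bigl(\alpha g_1(y_i)+g_2(x_i,y_i)\bigr)+\sum_{b(k)<i\le k}g_1(y_i)
\le\beta k+O(1).
$$
By (\ref{eq-Z}), at most $m^{\beta k+o(k)}$ of them meet $\ell$.

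(i) Fix an expansion as in the statement. Let $Q_k$ be its square of level $k$, and let
$a_k=\frac1k\sum_{i\le k}g_2(x_i,y_i)$, a bounded sequence. Then
$$
-\frac1k\log\|Q_k\|=\frac1k\sum_{i\le k}\bigl(g_1(y_i)+g_2(x_i,y_i)\bigr)+(a_{b(k)}-a_k)+o(1).
$$
Define
\begin{equation}\label{eq-kj}
k_0=1,\qquad k_{j+1}=\lceil k_j/\alpha\rceil .
\end{equation}
Since $b(k_{j+1})=k_j$, the differences $a_{b(k)}-a_k$ telescope along $(k_j)$, so their lower limit is at
most zero. Thus for each $\eps>0$ we have $\|Q_k\|\ge m^{-(\beta+\eps)k}$ for infinitely many $k$. By
(\ref{eq-Z}), at most $m^{(\beta+\eps)k+o(k)}$ squares of level $k$ with this property meet $\ell$.
Those of level at least $k'$ cover our set, for any $k'$. Hence its $(\beta+2\eps)$-dimensional Hausdorff
measure is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-carpet}{\rm(i)}]
Put $d=\log_m\rho$, $a_j=\log_nt_j$ and $a=\max_ja_j$, so that $\dim_A(K)=d+a$. Let $\delta=\log_m2$.
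If $c\in[0,1]$ and the numbers $e_j$ satisfy $\sum_jm^{-e_j}=1$, then
$$
g_1(j)=(\min\{d,e_j\}-c)^++\delta,\qquad g_2(i,j)=(a_j-1+c)^+
$$
satisfy (\ref{eq-kraft}), because $m^{-g_1(j)}\le\frac12m^c(m^{-d}+m^{-e_j})$.

For (\ref{eq-H}), take $e_j=\dim_H(K)-a_j$ and $c=(1+d-a)/2$. Each of the two positive parts is at most
$(d+a-1)/2$. If both are nonzero, their sum is at most $e_j+a_j-1=\dim_H(K)-1$. So
Lemma~\ref{lem-upper}(i) gives (\ref{eq-H}) with an error $\delta$.

For (\ref{eq-B}), let $\beta$ be its right side; then $0\le\beta\le d$. Take $e_j=\log_m(|D|/t_j)$ and
$c=d-\beta$. The first positive part is at most $\beta$, and the second is at most
$d+a-1-\beta\le\alpha\beta$. If both are nonzero, then
$$
\alpha(g_1-\delta)+g_2\le\log_n|D|-1+(1-\alpha)c=\dim_B(K)-1-(1-\alpha)\beta\le\alpha\beta .
$$
In all cases $\alpha g_1+g_2\le\alpha(\beta+\delta)$ and $g_1\le\beta+\delta$. So
Lemma~\ref{lem-upper}(ii) gives (\ref{eq-B}) with an error $\delta$.

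Passing to the $r$-th power replaces $\delta$ by $\delta/r$, and we let $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-carpet}{\rm(ii)}]
Let $q=2r+1$, $m=q^r$ and $n=2q^{r+1}$. These bases are independent, since $m$ is odd and $n$ is even,
and $\alpha\to1$ as $r\to\infty$. Put
$$
\rho=\lfloor m^{s^*/2}\rfloor,\qquad t=\lfloor n^{s^*/2}\rfloor,\qquad t'=\lfloor n^{s-s^*/2}\rfloor,
$$
so that $1\le t'\le t$. Let $K_r$ have the digits $(i,0)$ with $i<t$, and $(i,j)$ with $i<t'$ and
$j<\rho$. By (\ref{eq-dims}), its three dimensions have the required limits.

Fix a large $r$ and define $k_j$ by (\ref{eq-kj}). For even $j$, let $X_j$ be the set of numbers whose
base $n$ digits are less than $t$ in the positions $(k_j,k_{j+1}]$ and zero elsewhere. Let $Y_j$ be the
set of numbers whose base $m$ digits are less than $\rho$ in the positions $(k_{j+1},k_{j+2}]$ and zero
elsewhere. Every sum over even $j$ of points $(x^{(j)},y^{(j)})\in X_j\times Y_j$ belongs to $K_r$, and
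$$
\log|X_j\times Y_j|=(1-\alpha)k_{j+2}\dim_A(K_r)+O(1)\quad\mbox{as}\ j\to\infty .
$$
Since $n^{k_{j+1}}\le m^{k_{j+2}}$, the number $n^{k_{j+1}}$ divides $2^{k_{j+1}}m^{k_{j+2}}$. So for
$(x,y)\in X_j\times Y_j$ the difference $y-x$ is a multiple of $2^{-k_{j+1}}m^{-k_{j+2}}$. Its absolute
value is less than $m^{1-k_{j+1}}$. By the pigeonhole principle, $y-x$ takes a single value $z_j$ on a set
$S_j\subset X_j\times Y_j$ with
\begin{equation}\label{eq-Sj}
\log|S_j|\ge(1-\alpha)k_{j+2}\,\Gamma-O(1),\qquad\Gamma:=\dim_A(K_r)-1-\frac{\log2}{\log(n/m)}\,.
\end{equation}
Choose independent uniform points in the sets $S_j$ and add them. The sum lies in $K_r$ and on the line
$\ell:\ y=x+\sum z_j$. The first $k_{j+2}$ digits of its $y$-coordinate determine the points chosen in
$S_0,S_2,\dots,S_j$. So for $k_{j+2}\le k\le k_{j+4}$, the law of this coordinate gives each $m$-adic
interval of length $m^{-k}$ mass at most $(|S_0||S_2|\cdots|S_j|)^{-1}$. By Lemma~\ref{lem-bill},
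$$
\dim_H(K_r\cap\ell)\ge(1-\alpha)\,\Gamma\,(\alpha^2+\alpha^4+\cdots)=\frac{\alpha^2\,\Gamma}{1+\alpha}\,.
$$
As $r\to\infty$, this tends to $(s^*-1)/2$. Further, if $\dim_H(K_r)>1$, then by Marstrand's theorem
\cite{Marstrand} there are oblique slices of dimension arbitrarily close to $\dim_H(K_r)-1$. The matching
upper bound is (\ref{eq-H}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-carpet}{\rm(iii)}]
Here the commensurability comes from the choice of slope, somewhat as in \cite{NPS}. Put $q_0=0$, and for
$j\ge1$,
$$
p_j=\lceil(1+1/\alpha)q_{j-1}\rceil+3,\qquad q_j=\lfloor p_j/\alpha\rfloor,\qquad
\Lambda_j=n^{q_{j-1}}m^{-p_j}\Z+[0,\tfrac14m^{-q_j}].
$$
The spacing and the length of the intervals forming $\Lambda_j$ are both at most $\frac18m^{-q_{j-1}}$.
So every closed interval of length $\frac14m^{-q_{j-1}}$ contains one of them, and there exists
$\lambda\in[\frac14,\frac12]\cap\bigcap_j\Lambda_j$.

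Let $X$ be the set of $x\in[0,1]$ whose base $n$ digits vanish outside $\bigcup_j(p_j,q_j]$. Given
$x\in X$ and $j$, write $x=x'+x''$ with $x'\in n^{-q_{j-1}}\Z\cap[0,1)$ and
$0\le x''\le n^{-p_j}\le m^{-q_j}$. Then $\lambda x\in m^{-p_j}\Z+[0,\frac34m^{-q_j}]$, so the base $m$
digits of $\lambda x$ vanish in the positions $(p_j,q_j]$. Thus $(x,\lambda x)\in K_G$ for all $x\in X$.
By Lemma~\ref{lem-bill}, $\dim_H(X)$ is at least the lower density of $\bigcup_j(p_j,q_j]$. Since
$q_j/p_j\to1/\alpha$ and $p_{j+1}/p_j\to(1+\alpha)/\alpha^2$, this density is
$$
\frac{1/\alpha-1}{(1+\alpha)/\alpha^2-1}=\frac{\alpha(1-\alpha)}{1+\alpha(1-\alpha)}\,.
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
For a carpet of Hausdorff dimension $s$, both terms in the formula for $\dim_A$ are at most $\min\{1,s\}$.
So the right side of (\ref{eq-H}) is at most $\max\{0,\,s-1,\,\min\{1,s\}-\frac12\}=\Psi(s)$.

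For a general $K$, let $D_r$ be the set of words of length $r$ which occur in expansions of points of $K$.
Then $K$ is contained in the carpet $K(D_r)$ with bases $m^r,n^r$. Kenyon and Peres \cite{KP} proved that
$\dim_H(K(D_r))\to\dim_H(K)$ for every closed $T$-invariant $K$. Since $\Psi$ is continuous, the upper
bound follows.

Optimality is trivial for $s\le1/2$. For $s>1/2$, apply Theorem~\ref{th-carpet}(ii) with
$s^*=\min\{2s,2\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-lower}]
We may assume that $|V_i|=t$ for all $i$. Put $C=\lceil n|\lambda|\rceil+2$ and $\eta=\eps/6$. We identify
base $m$ words of length $L$ with residues modulo $m^L$.

\smallskip
{\em Step 1: most offsets are good.} Consider a window of levels $(k,k+L]$, with any $k$. For a word $\bx$
in ${\bf V}=\prod_{b(k)<i\le b(k+L)}V_i$ and a residue $v$, which we call the offset, let
$$
\pi(\bx)=\Bigl\lfloor\lambda m^{k+L}\sum_{b(k)<i\le b(k+L)}x_in^{-i}\Bigr\rfloor,\qquad
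{\bf V}(v)=\{\bx\in{\bf V}:\ v+\pi(\bx)\in B^L\}.
$$
The mean of $|{\bf V}(v)|$ over $v$ is $|{\bf V}|\,|B|^Lm^{-L}\ge m^{\gamma_0L}/n$. We claim that
\begin{equation}\label{eq-max}
\max_v|{\bf V}(v)|\le m^{\gamma_0L+o(L)}\quad\mbox{as}\ L\to\infty,
\end{equation}
uniformly in $k$ and $(V_i)$. Let $Q$ be the square of level $k$ at the origin, and take $0\le v<m^L$. For
$\bx\in{\bf V}(v)$, the descendant of $Q$ with block $(\bx;\,v+\pi(\bx))$ meets one of the lines
$y=\lambda x+vm^{-k-L}+qm^{-k}$, with $q\in\Z$ and $|q|\le C$. Fix $L_1$, and cut the window into
$\lfloor L/L_1\rfloor$ windows of length $L_1$ and a remainder. In each of these windows at most
$nm^{(1+\gamma_0)L_1}$ blocks can occur. For large $L$, (\ref{eq-count}) gives
$$
|{\bf V}(v)|\le3C\,(mn)^{L_1}(mn)^{L/L_1}m^{\gamma_0L}.
$$
Since $L_1$ is arbitrary, (\ref{eq-max}) follows.

Let $J=\lceil m^{\gamma_0L}/(2n)\rceil$ and $S=\{v:\ |{\bf V}(v)|\ge J\}$. The offsets outside $S$
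contribute at most half of the mean, so $S$ has density at least $m^{-o(L)}$ by (\ref{eq-max}). Call $v$
\emph{good} if it differs from some $v'\in S$ in at most $\eta L$ digits, and \emph{bad} otherwise. By the
bounded differences inequality \cite{McD}, if two sets of words are at Hamming distance at least $\eta L$,
then the product of their densities is at most $\exp(-\eta^2L)$. So the density of bad offsets is at most
some $\kappa=\kappa(L)$ which tends to zero. We may take $\kappa\ge1/J$.

For good $v$, fix $v'$ as above and a set $F(v)\subset{\bf V}(v')$ of $J$ words. For bad $v$, let $F(v)$
be any set of $J$ words in ${\bf V}$. We claim that
\begin{equation}\label{eq-carry}
\begin{gathered}
\mbox{if $v$ is good, $\bx\in F(v)$, and $e$ is an integer with $|e|\le C$, then}\\
\mbox{$v+\pi(\bx)+e$ has at most $4\eta L+2C$ digits outside $B$.}
\end{gathered}
\end{equation}
Indeed, when a number $\sum e_im^i$ with $|e_i|<m$ is added to a word, all carries are $0$ or $\pm1$. A
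place where $e_i=0$ and the digit is in $B$ passes no carry, because $0,m-1\notin B$. So if the word has
$p$ digits outside $B$, and $q$ of the $e_i$ are nonzero, then the sum has at most $2(p+q)$ digits outside
$B$. Now start from $v'+\pi(\bx)\in B^L$, add $v-v'$, and then add $e$.

\smallskip
{\em Step 2: bad offsets are rare on every line.} Let $M=NL$ and $k_j=k+(j-1)L$. Write $\pi_j$ and $F_j$
for the objects of Step 1 in the window $(k_j,k_j+L]$. We subdivide $I$ in $N$ stages. At stage $j$ we have
an interval of length $n^{-b(k_j)}$, with left endpoint $x'$, say. Put
$$
v_j=\lfloor m^{k_j+L}(\lambda x'+z)\rfloor\bmod m^L,
$$
and pass to a subinterval by appending any word $\bx_j\in F_j(v_j)$. This produces $J^N$ final intervals,
on which $x_i\in V_i$ as required. For each $x$ in a final interval, the digits of $y$ in the $j$-th window
form a word $v_j+\pi_j(\bx_j)+e$ with $|e|\le C$.

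Fix $\mathcal J\subset\{1,\dots,N\}$, and consider the final intervals for which $v_j$ is bad exactly when
$j\in\mathcal J$. For $x$ in such an interval, the $j$-th block of $(x,y)$ belongs to
$$
G_j=\bigcup_v\bigl\{(\bx;\ v+\pi_j(\bx)+e):\ \bx\in F_j(v),\ |e|\le C\bigr\},
$$
where $v$ runs over the bad offsets if $j\in\mathcal J$, and over all offsets otherwise. Thus
$|G_j|m^{-L}$ is at most $3CJ\kappa$ in the first case, and at most $3CJ$ in the second. The integer
$\lfloor m^k(\lambda x+z)\rfloor$ takes at most $C$ values on $I$. Each value determines a square of level
$k$ and a line of slope $\lambda$ containing $(x,y)$. Distinct final intervals give distinct descendants
of level $k+M$. So for $N\ge N_0$, by (\ref{eq-count}), there are at most
$C(3CmJ)^N\kappa^{|\mathcal J|}$ intervals of this kind.

Choose $L$ so large that $6Cm\kappa^\eta<1$, $2C\le\eta L$ and $J\ge2m^{\gamma L}$. Summing over
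$\mathcal J$, we see that at most $C(6Cm\kappa^\eta)^NJ^N$ final intervals have $\eta N$ or more bad
offsets. For large $N$ this leaves at least $J^N/2\ge m^{\gamma M}$ intervals. On these, by
(\ref{eq-carry}), the number of digits of $y$ outside $B$ is at most $\eta NL+N(4\eta L+2C)\le\eps M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-spec}]
Let $\delta_r$ be the largest oscillation of $\frac1r\sum_{k<r}\varphi\circ T^k$ on a cylinder of length
$r$. Then $\delta_r\to0$ by uniform continuity. The function $\varphi_{qr}$ differs by at most $\delta_r$
from the mean of $\varphi_r$ over the $q$ successive subwords, so $|P_{qr}(\tau)-P_r(\tau)|\le|\tau|\delta_r$.
Hence $P(\tau)$ exists, and
\begin{equation}\label{eq-Pr}
|P(\tau)-P_r(\tau)|\le|\tau|\delta_r .
\end{equation}

{\em The upper bound.} Fix $\tau$ and put $\mu=\max(\tau\varphi)$. Pass to the $r$-th power, with all
digits $(u,v)$ allowed. Define
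$$
a(v)=\log_{n^r}\sum_un^{r\tau\varphi_r(u,v)},\quad e_1(v)=P_r(\tau)-a(v),\quad
e_2(u,v)=a(v)-\tau\varphi_r(u,v).
$$
Then $\sum_vm^{-re_1(v)}=1$ and $\sum_un^{-re_2(u,v)}=1$; in particular, $e_1,e_2\ge0$. As in the proof of
Theorem~\ref{th-carpet}(i), the functions $g_i=(\min\{1,e_i\}-\frac12)^++\frac1r$ satisfy
(\ref{eq-kraft}) for the bases $m^r,n^r$, with $c=\frac12$. The sum of the two positive parts is at most
$\Psi(e_1+e_2)$. Since $\Psi$ is $1$-Lipschitz and $\tau\varphi_r\le\mu$,
$$
g_1+g_2\le\Psi\bigl(P_r(\tau)-\tau\varphi_r\bigr)+\tfrac2r\le\Psi(P_r(\tau)-\mu)+\mu-\tau\varphi_r+\tfrac2r .
$$
On $E_\theta$, all limit points of the averages of $\varphi_r$ are within $\delta_r$ of $\theta$. Applying
Lemma~\ref{lem-upper}(i) and letting $r\to\infty$, we obtain
\begin{equation}\label{eq-gen}
\dim_H(E_\theta\cap\ell)\le\Psi(P(\tau)-\mu)+\mu-\tau\theta .
\end{equation}
Under (\ref{eq-range}) the right side equals $P(\tau)-\tau\theta-1$, as required.

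\smallskip
{\em The lower bound.} Let $\ell$ be the line $y=\lambda x+z$, and fix $0<\gamma<f(\theta)-1$; if there is
no such $\gamma$, there is nothing to prove. We first find $d_1,d_2$ with $d_1+d_2>1+\gamma$, integers
$r_j\to\infty$ with $r_j\mid r_{j+1}$, and digit sets $D_j$ for the bases $m^{r_j},n^{r_j}$, such that
\begin{itemize}
\item[(a)] the set $B_j$ of nonempty rows of $D_j$ contains neither $0$ nor $m^{r_j}-1$;
\item[(b)] $|B_j|\ge m^{d_1r_j}$, and each nonempty row has at least $n^{d_2r_j}$ elements;
\item[(c)] $\max_{D_j}|\varphi_{r_j}-\theta|\to0$.
\end{itemize}
Two applications of the Gibbs variational formula give
$$
P_r(\tau)=\max_\bp\bigl(d(\bp)+\tau\E\varphi_r\bigr),\qquad d(\bp):=\frac{H(v)+\alpha H(u\mid v)}{r}\,,
$$
where $\bp$ runs over the laws of a random pair of words $(u,v)$ of length $r$. By (\ref{eq-Pr}),
$$
f(\theta)\le\inf_\tau\ \max_{\bp,\ |e|\le\delta_r}\bigl(d(\bp)+\tau(\E\varphi_r+e-\theta)\bigr).
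$$
The function $d$ is continuous and concave. So the minimax theorem yields $\bp$ with $d(\bp)\ge f(\theta)$
and $|\E\varphi_r-\theta|\le\delta_r$. As in \cite{FJS}, approximate $\bp$ by a rational vector, and take
all concatenations of $q$ pairs $(u,v)$ having exactly these frequencies. For large, suitably divisible
$q$, Stirling's formula shows that this digit set has about $m^{qH(v)}$ nonempty rows, all of the same size,
about $n^{q\alpha H(u\mid v)}$. Since $d(\bp)>1$, the number of rows is exponentially large, and we may delete
the two extreme rows. Letting $r\to\infty$ along a subsequence on which both terms of $d(\bp)$ converge,
we get (a)--(c).

Apply Lemma~\ref{lem-lower} for the bases $m^{r_j},n^{r_j}$, with $B_j$, $t=\lceil n^{d_2r_j}\rceil$,
$\gamma$ and $\eps=1/j$. It gives some $M_j\ge1/\alpha$; put $L_j=r_jM_j$. Choose integers $p_j$ divisible
by $L_1\cdots L_j$, with $p_j\ge jL_j$ and $\alpha p_{j+1}\ge2p_j$. Call $(p_j,p_{j+1}]$ the $j$-th
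\emph{phase}, and cut it into windows of length $L_j$. We use the windows of the phases $j\ge2$, except for
the first window of each phase. Up to position $k$, the windows have length $o(k)$, and the used ones cover
all but $o(k)$ positions.

We construct $x\in[0,1]$ by going through the used windows in order. At a window $(k,k+L_j]$ of phase $j$,
we apply Lemma~\ref{lem-lower} at level $k/r_j$ and choose uniformly one of the intervals it provides. This
fixes the base $n$ digits of $x$ in the positions
$$
\bigl(r_j\,b(k/r_j),\ r_j\,b(k/r_j+M_j)\bigr]\subset(\alpha p_j,\alpha p_{j+1}].
$$
These ranges are disjoint, and all other digits of $x$ are set to zero. It remains to specify the sets $V_i$
in the lemma. Let $x'$ be the left endpoint of the current interval, and $y'=\lambda x'+z$. A base
$n^{r_j}$ digit being chosen occupies $r_j$ positions, all in one phase $j'\in\{j-1,j\}$. Split it into words
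$u$ of length $r_{j'}$, and let $v$ be the word of $y'$ in the same positions as $u$. We allow those values
of the digit for which $(u,v)\in D_{j'}$ whenever $v\in B_{j'}$. By (b), at least $n^{d_2r_j}$ values are
allowed.

Let $\nu$ be the law of $x$. After the windows up to position $k$, the current interval has length
$m^{-k+o(k)}$ and mass at most $m^{-\gamma k+o(k)}$. In particular, $\nu$ has no atoms, so $x$ almost surely
lies in all the chosen intervals. By Lemma~\ref{lem-bill}, it suffices to show that $(x,y)\in E_\theta$ for
every such $x$, where $y=\lambda x+z$.

Cut the expansion of $y$ into words of length $r_j$ in phase $j$. By Lemma~\ref{lem-lower}, the words
belonging to the respective sets $B_j$ cover all but $o(k)$ of the first $k$ positions. By (a), every run
of $0$'s or of $(m-1)$'s among the first $k$ digits of $y$ therefore has length $o(k)$. At the window
starting at $k$ we used only the first $\alpha k+o(k)$ digits of $y'$, and $|y-y'|\le m^{-k+o(k)}$. If these
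digits differed from those of $y$, then $y$ would have such a run of length $(1-\alpha)k-o(k)$. So they agree
for large $k$. It follows that all but $o(k)$ of the first $k$ positions of $(x,y)$ are covered by disjoint
words from the sets $D_j$, with $j\to\infty$. By (c) and $\delta_{r_j}\to0$, we have $(x,y)\in E_\theta$.
\end{proof}

\section{Concluding remarks}

1. The equality in Theorem~\ref{th-spec} can fail without (\ref{eq-range}), even on the diagonal. Let
$\varphi$ be the indicator of $x_1y_1\ne0$, so that $E_0\supset K_G$ and $f(0)=\log_m(2m-1)$. In the proof of
Theorem~\ref{th-carpet}(ii) take $s=1$ and $s^*=2$; then $K_r=K_G$. The set $X_j\cap Y_j$ contains the
$q^{k_{j+1}}$ multiples of $q^{-(r+1)k_{j+1}}$ in $[0,m^{-k_{j+1}})$, so (\ref{eq-Sj}) holds with $z_j=0$.
Thus $\liminf_r\dim_H(A_0)\ge1/2$, whereas $f(0)-1\to0$.

2. The denominator $1+\alpha$ in (\ref{eq-B}) is also sharp. Fix integers $1\le r<r'$ and take $m=q^r$,
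$n=2q^{r'}$ with $q$ odd. The construction leading to (\ref{eq-Sj}) applies unchanged, and counting at level
$k_{j+2}$ gives a slice of upper box dimension at least $\Gamma/(1+\alpha)$. As $q\to\infty$, we have
$\alpha\to r/r'$ and $\Gamma\to s^*-1$.

3. The optimality in Theorem~\ref{th-main} is over all independent pairs of bases. We have not determined
the best bound for a fixed pair, such as $2$ and $3$, when $1/2<s<3/2$. Likewise, outside the range given by
(\ref{eq-range}) we know only that $\dim_H(A_\theta)$ lies between $f(\theta)-1$ and the bound
(\ref{eq-gen}). The first remark suggests that the answer there depends on the common factors of $m$ and $n$.

\end{document}
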